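# Vector Bundles on the Moduli Stack of $G$-bundles over a Curve

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a smooth connected projective curve of any genus over an algebraically closed field $k$ of any characteristic. Let $G$ be a simple and simply connected algebraic group over $k$, and $\mathcal M=\mathcal M_{G,X}$ the stack of $G$-bundles on $X$.

The line bundles on $\mathcal M$ are the powers of a positive generator $\mathcal L$. Over $\mathbb C$ this is due to Laszlo and Sorger [L-S] for the classical groups and $G_2$, and to Sorger ([So], Theorem 1.1) for the remaining groups; see also [T]. Faltings [F] proved it in every characteristic. In this note we pass from rank one to arbitrary rank.

For a finite subscheme $D\subset X$, let $G_D$ be the algebraic group $R\mapsto G(\mathcal O_D\otimes R)$. The trivializations along $D$ form a $G_D$-torsor over $\mathcal M$. A finite dimensional representation $W$ of $G_D$ therefore defines a vector bundle $\mathcal E(W)$ on $\mathcal M$, called an *evaluation bundle*. Put
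$$G(\mathbb O)=\varprojlim G_D=\prod_{x\in X}G(\widehat{\mathcal O}_x).$$
By a representation of $G(\mathbb O)$ we mean a finite dimensional algebraic representation of some $G_D$. If $D$ is a reduced point $x$, so that $G_D=G$, we write $\mathcal E_x(W)$.

**Theorem 1.1.—** *Every vector bundle $\mathcal V$ on $\mathcal M$ has a unique finite decreasing filtration by subbundles $(\mathcal V^m)_{m\in\mathbb Z}$ such that*
$$\mathcal V^m/\mathcal V^{m+1}\simeq\mathcal L^{m}\otimes\mathcal E(W_m)$$
*for representations $W_m$ of $G(\mathbb O)$. For each $m$, the assignment $\mathcal V\mapsto W_m$ is an exact functor.*

Since $G(\mathbb O)$ has no nontrivial character, the case of rank one reads $\operatorname{Pic}(\mathcal M)=\mathbb Z\mathcal L$. Let $R(G)$ be the representation ring of $G$.

**Corollary 1.2.—** *The Grothendieck ring of vector bundles on $\mathcal M$ is*
$$\mathbb Z[\mathcal L^{\pm1}]\otimes\bigotimes_{x\in X(k)}R(G).$$

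Over $\mathbb C$, the least dimension $n(G)$ of a nontrivial representation of $G$ is as follows:

| Type of $G$ | $A_r$ | $B_r\ (r\ge3)$ | $C_r$ | $D_r\ (r\ge4)$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|---|---|---|---|
| $n(G)$ | $r+1$ | $2r+1$ | $2r$ | $2r$ | $27$ | $56$ | $248$ | $26$ | $7$ |

**Corollary 1.3.—** *Suppose $k=\mathbb C$. Every vector bundle of rank $<n(G)$ on $\mathcal M$ is a direct sum of powers of $\mathcal L$. The bound is sharp: the indecomposable bundles of rank $n(G)$ are exactly the $\mathcal L^m\otimes\mathcal E_x(W)$, with $m\in\mathbb Z$, $x\in X$ and $W$ irreducible of dimension $n(G)$.*

The filtration of Theorem 1.1 cannot be replaced by a direct sum. Over $\mathbb C$ the extensions between the irreducible constituents are given by conformal blocks, see (4.5). The theorem also holds with parabolic structures, see (4.6).

The description of the Picard group has been extended to reductive groups [B-H], to parahoric group schemes [H], [D-H], and to families of curves [F-V]. These results concern rank one. In higher rank, Teleman [T] computed the cohomology of $\mathcal L^m\otimes\mathcal E(W)$ for irreducible $W$, and Teleman and Woodward [T-W] computed the index of tautological $K$-classes. To my knowledge, arbitrary vector bundles on $\mathcal M$ had not been described, even for $SL_2$.

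Theorem 1.1 resembles the theorem of Barth–Van de Ven, Tyurin and Sato that bundles of finite rank on $\mathbb P^\infty$ split ([B-V], [Ty], [Sa]). That statement is false for the affine Grassmannian at a point $x$: the bundles $\mathcal E_x(W)$ give counterexamples. We show that a bundle coming from $\mathcal M$ does split on the Schubert varieties at a *general* point. For this we modify the trivial $G$-bundle at $n$ generic points at once. Symmetry in the points and a computation of torus weights bound the instability of $\mathcal V$ from above, while Bogomolov's inequality bounds it from below. For large $n$ the two bounds meet.

The existence of $\mathcal L$ is an input to the proof. So are Langer's results on semistable sheaves, which make the argument work in all characteristics.

## 2. Evaluation Bundles

**(2.1)** *Uniformization and Schubert varieties.* Let $T\subset G$ be a maximal torus, $\Lambda$ its cocharacter lattice, and $\mathcal Q=G(k((z)))/G(k[[z]])$ the affine Grassmannian.

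For a nonempty finite set $S\subset X$, let $\mathcal Q_S$ be the ind-scheme of $G$-bundles trivialized on $X-S$. Local coordinates identify it with $\mathcal Q^S$. The map $q_S:\mathcal Q_S\to\mathcal M$ is a torsor under the ind-group $\Gamma_S:R\mapsto G(\mathcal O(X-S)\otimes R)$ ([D-S], [L-S]). Thus vector bundles on $\mathcal M$ are the same as $\Gamma_S$-equivariant vector bundles on $\mathcal Q_S$. For every point $x$, the bundle $q_x^*\mathcal L$ is the ample generator $\mathcal O(1)$ of $\operatorname{Pic}(\mathcal Q)$ ([So], [F]).

Fix a simple root $\alpha$. Let $\lambda\in\Lambda$ be a positive multiple of the corresponding fundamental coweight, $Y^\circ\subset\mathcal Q$ the $G(k[[z]])$-orbit of $z^\lambda$, and $Y$ its closure. The letter $Y$ will always denote one of these varieties. We use the following standard facts ([M], [F], [P-R]).

$a)$ Each $Y$ is normal and projective, and contains the base point. The ind-scheme $\mathcal Q$ is reduced and is the increasing union of the $Y$.

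$b)$ The orbit $Y^\circ$ is an affine space bundle over $G/P$, with $P$ a maximal parabolic subgroup. All orbits have even dimension, so $Y-Y^\circ$ has codimension $\ge2$. Hence the divisor class group of $Y^n$ is $\operatorname{Cl}(Y)^n=\mathbb Z^n$. We write $e>0$ for the class of $\mathcal O(1)$ in $\operatorname{Cl}(Y)=\mathbb Z$.

$c)$ A Bott–Samelson resolution $\widetilde Y\to Y$ is a tower of $\mathbb P^1$-bundles. It contains a curve mapping isomorphically onto a line of $Y$, that is, a $\mathbb P^1$ on which $\mathcal O(1)$ has degree one. One has $H^1(\widetilde Y,\mathcal O(m))=0$ for $m\ge0$. The Iwahori subgroup acts on $\widetilde Y$ with a dense orbit and a separable orbit map. So the global vector fields on $\widetilde Y$ span the tangent space at a general point.

**(2.2)** *Morphisms.* Suppose $x\notin D$. The group $G_D$ is generated by its root subgroups, which lift to $\Gamma_x$. Hence some variety mapping to $\Gamma_x$ dominates $G_D$. By generic flatness, $\Gamma_x\to G_D$ is an epimorphism of fppf sheaves.

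The bundle $q_x^*\mathcal E(W)$ is trivial with fibre $W$, and $\Gamma_x$ acts on $W$ through $G_D$. Since $H^0(Y,\mathcal O)=k$ and $H^0(Y,\mathcal O(m))=0$ for $m<0$, we obtain
$$\operatorname{Hom}\bigl(\mathcal L^m\otimes\mathcal E(W),\mathcal L^{m'}\otimes\mathcal E(W')\bigr)=\begin{cases}0&\text{if }m>m',\\ \operatorname{Hom}_{G(\mathbb O)}(W,W')&\text{if }m=m'.\end{cases}\tag{2.2.1}$$
Consequently a filtration as in Theorem 1.1 is unique, every morphism respects it, and the $W_m$ are functorial.

The next statement is a group version of the classical fact that finite dimensional modules over a complex current algebra are supported on a finite subscheme.

**Proposition 2.3.—** *Suppose $k$ is uncountable. Let $\mathcal U$ be a vector bundle on $\mathcal M$ such that $q_x^*\mathcal U$ is trivial for all $x$ outside a countable set $\Sigma\subset X(k)$. Then $\mathcal U$ is an evaluation bundle.*

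*Proof:* We may assume that $\Sigma$ is not empty. Let $W$ be the fibre of $\mathcal U$ at the trivial bundle, $N$ its dimension, and $A$ the ring of rational functions on $X$ that are regular at every point of $\Sigma$.

*Step 1: a representation of $G(A)$.* Let $S\subset X-\Sigma$ be finite and $y\in S$. A closed fibre of the projection of $\mathcal Q_S$ forgetting the factor $y$ classifies the modifications at $y$ of a fixed bundle. That bundle is trivial on $X-y$. So the fibre, with its map to $\mathcal M$, is isomorphic to $\mathcal Q_y$, and $\mathcal U$ is trivial on it.

By cohomology and base change and induction on $|S|$, the bundle $q_S^*\mathcal U$ is trivial on each $Y^S$. It is therefore trivial on $\mathcal Q_S$, with space of sections $W$. The resulting actions of the $\Gamma_S$ on $W$ are compatible as $S$ grows. They give homomorphisms
$$\rho:G(A\otimes R)\to GL(W\otimes R),$$
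functorial in the $k$-algebra $R$.

*Step 2: root subgroups.* For a root $\beta$ with root subgroup $u_\beta$, put
$$A_\beta=\{a\in A:\rho(u_\beta(a))=1\}.$$
This is an additive group. Conjugation by $\beta^\vee(A^\times)$ shows that it is stable under multiplication by squares of units. In particular it is a $k$-subspace. Its intersection with any finite dimensional subspace of $A$ is defined by $N^2$ polynomial equations, so its codimension in $A$ is at most $N^2$.

Choose a nonconstant $b\in A$. For all but countably many $c\in k$ the function $b-c$ is a unit, and then $(b-c)^2A_\beta\subset A_\beta$. Interpolating in $c$ gives $b^2A_\beta\subset A_\beta$. So some nonzero polynomial in $b^2$ annihilates $A/A_\beta$. Taking the product over all roots, we find $f\ne0$ in $A$ with $fA\subset A_\beta$ for every $\beta$. As affine spaces are reduced, $\rho$ is trivial on $u_\beta(fA\otimes R)$ for every $R$.

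*Step 3: the congruence subgroup.* Let $R$ be a finite local $k$-algebra, and let $g\in G(A\otimes R)$ be congruent to $1$ modulo $f^2$. We claim that $\rho(g)=1$.

Choose roots $\beta_1,\dots,\beta_M$ such that the product of their root subgroups is dense in $G$. For $c\in k^M$ put $g_c=\prod_j u_{\beta_j}(c_jf^2)$, so that $\rho(g_c)=1$. For each $y\in\Sigma$, the condition that $g_c(y)g(y)$ lie in the big cell $U^-TU^+$ defines an open subset of $k^M$. This subset is nonempty: by density if $f(y)\ne0$, and because $g_c(y)g(y)=1$ if $f(y)=0$. Choose $c$ in all these countably many open sets.

The closed points of $\operatorname{Spec}(A\otimes R)$ are those of $\Sigma$, so $g_cg$ is an $A\otimes R$-point of the big cell. Its three components are congruent to $1$ modulo $f^2$. The unipotent ones lie in $\ker\rho$ by Step 2. Since $G$ is simply connected, the torus component is a product of elements $\beta^\vee(v)$, where $v=1+fa$ is a unit and $a\in fA\otimes R$. These lie in $\ker\rho$ by the identity
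$$u_\beta(f)\,u_{-\beta}(a)=u_{-\beta}(a/v)\,\beta^\vee(v)\,u_\beta(f/v).$$
This proves the claim.

Now put $D=\operatorname{Spec}(A/f^2A)$ and take $x\notin\Sigma$. The kernel of $\Gamma_x\to G_D$ is an ind-scheme of ind-finite type, so the claim shows that $\rho$ is trivial on it. By (2.2), $\rho|_{\Gamma_x}$ factors through $G_D$, and $\mathcal U\simeq\mathcal E(W)$. ∎

## 3. Equality in Bogomolov's Inequality

**(3.1)** *Semistable sheaves.* Let $Z$ be a smooth projective variety of dimension $d\ge2$ over an algebraically closed field. Let $D_1,\dots,D_{d-1}$ be nef $\mathbb Q$-divisors whose product is not numerically trivial. Slopes of torsion-free sheaves are taken with respect to this product. A sheaf is *strongly semistable* if all its Frobenius pullbacks are semistable; in characteristic zero this just means semistable. For $R$ of rank $r$, put
$$\Delta(R)=c_1(R)^2-2r\operatorname{ch}_2(R).$$

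$a)$ If $R$ is strongly semistable, then $\Delta(R)D_2\cdots D_{d-1}\ge0$ ([L1], Theorem 3.2).

$b)$ Let $A$ be ample. Let $R$ be reflexive and strongly semistable for $A^{d-1}$, with $\Delta(R)A^{d-2}=0$. Then $\mathcal End(R)$ is a numerically flat vector bundle. In particular its pullback by any map $\mathbb P^1\to Z$ is trivial.

Indeed, $\mathcal End(R)$ is reflexive and strongly semistable ([L1], §6), with $c_1=0$ and $\operatorname{ch}_2\cdot A^{d-2}=0$. Any such sheaf is a numerically flat bundle, by [Si], Theorem 2 in characteristic zero and by [L2], 4.1 and 5.1 in positive characteristic.

$c)$ If the global vector fields on $Z$ span the tangent space at a general point, then semistable sheaves are strongly semistable. We recall the argument, which is that of [M-R]. Suppose $R$ is semistable and $\mathrm{Fr}^*R$ is not, and let $F$ be the maximal destabilizing subsheaf of $\mathrm{Fr}^*R$. By Cartier descent, the canonical connection induces a nonzero linear map $F\to(\mathrm{Fr}^*R/F)\otimes\Omega^1_Z$. Contracting with a suitable vector field gives a nonzero map $F\to\mathrm{Fr}^*R/F$, which the slopes forbid.

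**Proposition 3.2.—** *Let $Z$ be a tower of $\mathbb P^1$-bundles of dimension $d\ge2$ whose global vector fields span the tangent space at a general point. Let $H$ be a nef divisor with $H^d>0$, and $V$ a vector bundle of rank $N$ such that $2\operatorname{ch}_2(V)$ is numerically equivalent to $\kappa H^2$. Let $a_1\ge\dots\ge a_N$ be the Harder–Narasimhan slopes of $V$ for $H^{d-1}$, repeated according to the ranks and divided by $H^d$. Then*
$$\kappa\le a_1^2+\dots+a_N^2 .$$
*If equality holds, there are subbundles $0=V_0\subset\dots\subset V_N=V$ such that $V_i/V_{i-1}$ is a line bundle numerically equivalent to $a_iH$.*

*Proof:* Refine the Harder–Narasimhan filtration to one with stable torsion-free quotients $R_i$. Let $r_i$ be the rank of $R_i$ and $b_iH^d$ its slope, so that $\sum r_ib_i^2=\sum a_i^2$. Write
$$c_1(R_i)=r_ib_iH+\xi_i,\qquad \xi_iH^{d-1}=0 .$$

Let $A=H+\varepsilon A_0$, with $A_0$ ample and $\varepsilon>0$ small and rational. Then every $R_i$ is stable for each class $H^jA^{d-1-j}$. Indeed, for $H^{d-1}$ the slope of a subsheaf of smaller rank is less than that of $R_i$ by at least $1/N^2$. For each $H^jA_0^{d-1-j}$ the slopes of subsheaves are bounded above, so a small perturbation preserves the strict inequality. By (3.1 $c$), the $R_i$ are strongly semistable for all the classes $H^jA^{d-1-j}$.

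For $0\le j\le d-2$ put $S_j=H^jA^{d-2-j}$. Then $H^2S_j>0$. By the Hodge index theorem, the form $(D,D')\mapsto DD'S_j$ on divisors is negative semidefinite on the orthogonal of $H$. In particular, an isotropic vector orthogonal to $H$ lies in the kernel of the form.

Suppose that, for some $j$,
$$\xi_iHS_j=0\quad\text{for all }i.\tag{3.2.1}$$
Additivity of $\operatorname{ch}_2$ then gives
$$\Bigl(\sum a_i^2-\kappa\Bigr)H^2S_j=\sum_i\frac{\Delta(R_i)S_j}{r_i}+\sum_i\frac{-\xi_i^2S_j}{r_i}.\tag{3.2.2}$$
Every term on the right is nonnegative, by (3.1 $a$) and the Hodge index theorem. Since (3.2.1) holds for $j=d-2$, the inequality follows.

Now assume equality. If (3.2.1) holds for $j$, all terms of (3.2.2) vanish. Hence $\xi_iDS_j=0$ for every divisor $D$. For $j>0$ we take $D=A$ and obtain (3.2.1) for $j-1$, because $AS_j=HS_{j-1}$. By descending induction we reach $j=0$. There the form is nondegenerate on numerical classes, since $A$ is ample. So each $\xi_i$ is numerically trivial, and $\Delta(R_i)A^{d-2}=0$.

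Apply (3.1 $a$) to $R_i^{**}$. It follows that $\Delta(R_i^{**})A^{d-2}=0$ and that $R_i=R_i^{**}$ outside codimension three. By (3.1 $b$), $\mathcal End(R_i^{**})$ is a vector bundle that is trivial on every rational curve. On a tower of $\mathbb P^1$-bundles such a bundle is trivial, as one sees by descending it along the tower. But $R_i^{**}$ is stable, hence simple. So $r_i=1$, and $R_i^{**}$ is a line bundle numerically equivalent to $a_iH$.

Thus $V$ is an iterated extension of these line bundles on an open set $U$ whose complement has codimension $\ge3$. For any vector bundle on $Z$, restriction to $U$ is bijective on $H^0$ and $H^1$. The successive extensions therefore extend to $Z$, and the last one is isomorphic to $V$. ∎

## 4. The Vector Bundles on $\mathcal M_{G,X}$

**(4.1)** *Characteristic classes.* We use $\mathbb Q_\ell$-cohomology, with $\ell$ invertible in $k$, and trivialize Tate twists. Let $p_1,\dots,p_r$ be homogeneous generators of the Weyl-invariant polynomials on $\Lambda\otimes\mathbb Q_\ell$. Here $p_1$ is quadratic, the others have degree $\ge3$, and at most one is cubic.

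The class $p_i$ of the universal bundle on $X\times\mathcal M$ has the following Künneth components: a class $\pi_i$ of degree $2\deg p_i$, classes of degree $2\deg p_i-1$, and a class $\varphi_i$ of degree $2\deg p_i-2$. By the theorem of Atiyah and Bott, proved in any characteristic in [H-S], these components generate the ring $H^*(\mathcal M)$. We scale $p_1$ so that $\varphi_1=h:=c_1(\mathcal L)$.

Let $I$ be the ideal generated by the $\pi_i$. It vanishes on any family of bundles that is trivialized at a fixed point of $X$.

A $T$-bundle on $X$ of degree $\lambda\in\Lambda$ defines a map $BT\to\mathcal M$. Identify $H^*(BT)$ with the polynomials in a variable $\nu\in\Lambda\otimes\mathbb Q_\ell$. On $X\times BT$ the class $p_i$ becomes $p_i(\nu+\lambda[\mathrm{pt}])$. Thus the odd generators pull back to zero, and
$$\pi_i\mapsto p_i(\nu),\qquad\varphi_i\mapsto\partial_\lambda p_i(\nu).\tag{4.1.1}$$
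In particular the weight of $\nu\in\Lambda$ on the fibre of $\mathcal L$ is $(\lambda,\nu):=\partial_\lambda p_1(\nu)$. This is a nondegenerate, integral, Weyl-invariant symmetric form. We fix signs so that the point $z^\lambda\in\mathcal Q$ gives a $T$-bundle of degree $\lambda$.

**Lemma 4.2.—** *Let $\mathcal V$ be a vector bundle of rank $N$ on $\mathcal M$. There are rational numbers $m_1\ge\dots\ge m_N$ and linear forms $\mu_i$ on $\Lambda\otimes\mathbb Q$ such that, at every $T$-bundle of degree $\lambda$, the weights of $T$ on the fibre of $\mathcal V$ are*
$$m_i(\lambda,\cdot)+\mu_i\qquad(1\le i\le N).$$
*Moreover $c_1(\mathcal V)\equiv(\sum m_i)h$ and $2\operatorname{ch}_2(\mathcal V)\equiv(\sum m_i^2)h^2$ modulo $I$.*

We call the $m_i$ the *levels* of $\mathcal V$.

*Proof:* By (4.1.1), the Chern class $c_j(\mathcal V)$ pulls back to a polynomial $c_j(\lambda,\nu)$. This polynomial is homogeneous of degree $j$ in $\nu$ and has degree $\le j$ in $\lambda$. Its part of degree $j$ in $\lambda$ is a scalar multiple of $(\lambda,\nu)^j$. Its coefficients are rational, since it takes integer values on $\Lambda\times\Lambda$.

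At every point of $\Lambda\times\Lambda$, the polynomial
$$P=\sum_j(-1)^jc_j(\lambda,\nu)\,t^{N-j}$$
has $N$ integer roots in $t$, namely the weights of $\nu$ on the fibre. By Hilbert's irreducibility theorem, $P=\prod_i(t-w_i)$ with $w_i\in\mathbb Q[\lambda,\nu]$.

Now $P$ is homogeneous of degree $N$ in $(\nu,t)$ and has degree $N$ in $(\lambda,t)$. So each $w_i$ is linear in $\nu$ and of degree $\le1$ in $\lambda$. The part of $P$ of top degree in $(\lambda,t)$ is a binary form in $t$ and $(\lambda,\nu)$. Hence $w_i=m_i(\lambda,\nu)+\mu_i(\nu)$.

The formula for $c_1$ follows. Next write $2\operatorname{ch}_2(\mathcal V)\equiv\kappa h^2+\gamma\varphi$ modulo $I$, where $\varphi$ comes from the cubic generator $p$, if there is one. Compare the pullback of this class with $\sum w_i^2$. The terms quadratic in $\lambda$ give $\kappa=\sum m_i^2$. The terms linear in $\lambda$ show that $(\lambda,\nu)$ divides $\gamma\,\partial_\lambda p(\nu)$. Setting $\lambda=\nu$, we see that $p_1$ divides $\gamma p$. There is no nonzero invariant linear form, so $\gamma=0$. ∎

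**Proposition 4.3.—** *The levels of $\mathcal V$ are integers. For each $Y$ as in (2.1), and all but finitely many $x\in X$,*
$$q_x^*\mathcal V|_Y\simeq\mathcal O(m_1)\oplus\dots\oplus\mathcal O(m_N).$$

*Proof:* Choose a dense open set $X'\subset X$ with an étale function $\zeta$, and use $\zeta-\zeta(x)$ as the local coordinate at $x\in X'$. Let $C_n\subset X'^{\,n}$ be the complement of the diagonals. Modifying the trivial bundle at $n$ distinct points defines a morphism
$$C_n\times Y^n\to\mathcal M ,$$
which is invariant under the symmetric group $\mathfrak S_n$.

Let $\Omega$ be an algebraic closure of the function field of $C_n$, and let $Z=Y^n_\Omega$ be the geometric generic fibre. Denote by $V$ and $H$ the pullbacks of $\mathcal V$ and $\mathcal L$ to $Z$. Restricting to the factors through the base point shows that $H=\mathcal O(1)^{\boxtimes n}$, which is ample. By Lemma 4.2, we have in cohomology
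$$c_1(V)=\Bigl(\sum m_i\Bigr)H,\qquad2\operatorname{ch}_2(V)=\Bigl(\sum m_i^2\Bigr)H^2.\tag{4.3.1}$$

*Step 1: symmetry.* Let $F\subset V$ be a term of the Harder–Narasimhan filtration for $H$, and let $s$ be its rank. Each permutation extends to an automorphism of $\Omega$. It thus gives a semilinear automorphism of $Z$ which permutes the factors and commutes with the map to $\mathcal M$. This automorphism preserves $V$ and $H$, hence also $F$. So $c_1(F)\in\operatorname{Cl}(Z)=\mathbb Z^n$ is symmetric, and by (2.1 $b$)
$$c_1(F)=bH\qquad\text{with }b\in\tfrac1e\mathbb Z .$$
The denominator $e$ does not depend on $n$.

*Step 2: a test curve.* The group $T$ acts diagonally on $Z$ by changing the trivialization, and $V$ and $H$ are $T$-equivariant. Let $\alpha$ and $\lambda$ be as in the definition of $Y$. The orbit of $(z^\lambda,\dots,z^\lambda)$ under the diagonal $SL_2$ attached to $\alpha$ gives a nonconstant map
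$$c:\mathbb P^1\to Z^\circ:=(Y^\circ)^n_\Omega .$$
This map is equivariant for $\alpha^\vee(\mathbb G_m)$. The two fixed points of $\mathbb P^1$ go to $T$-bundles of degrees $n\lambda$ and $ns_\alpha\lambda$. An equivariant line bundle with weights $w$ and $w'$ at these two points has degree $\epsilon(w-w')/2$, for a fixed sign $\epsilon$. As $(s_\alpha\lambda,\alpha^\vee)=-(\lambda,\alpha^\vee)$, we get
$$\deg c^*H=n\delta,\qquad\delta=\epsilon\,(\lambda,\alpha^\vee)>0 .$$

The bundle $c^*V$ is an iterated extension of equivariant line bundles. By Lemma 4.2 there is a permutation $\sigma$ of $\{1,\dots,N\}$ such that their degrees are
$$\tfrac12n\delta\,(m_i+m_{\sigma(i)})+\tfrac12\epsilon\,(\mu_i-\mu_{\sigma(i)})(\alpha^\vee).$$
Put $B=\sum_i|\mu_i(\alpha^\vee)|$. Then every line subbundle of $\bigwedge^sc^*V$ has degree at most
$$n\delta\,(m_1+\dots+m_s)+B.\tag{4.3.2}$$

The group $G(\Omega[[z]])^n$ acts transitively on $Z^\circ$, through a connected algebraic group. By semicontinuity of $h^0$, the bound (4.3.2) also holds for a general translate of $c$. By a dimension count, a general translate avoids the locus where $F$ is not a subbundle, since this locus has codimension $\ge2$. On such a translate, $\det F$ is a line subbundle of $\bigwedge^sV$ of degree $bn\delta$. Hence
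$$b\le m_1+\dots+m_s+\frac B{n\delta}.$$
The numbers $e$, $B$, $\delta$ and $m_i$ are independent of $n$, and $b\in\frac1e\mathbb Z$. We may therefore fix $n$ so large that, for every term $F$,
$$b\le m_1+\dots+m_s.\tag{4.3.3}$$

*Step 3: comparison of the two bounds.* Let $a_1\ge\dots\ge a_N$ be the slopes of $V$, normalized as in Proposition 3.2. By (4.3.3), we have $\sum_{i\le s}(m_i-a_i)\ge0$ whenever $a_s>a_{s+1}$. By (4.3.1), this sum is zero for $s=N$. Summation by parts gives $\sum a_i(m_i-a_i)\ge0$, and so
$$\sum m_i^2\ \ge\ \sum a_i^2+\sum(m_i-a_i)^2.\tag{4.3.4}$$

Pull $V$ and $H$ back to $\widetilde Z=\widetilde Y^n_\Omega$. This does not change the slopes, because exceptional divisors have degree zero against $H^{\dim Z-1}$. By (2.1 $c$) and (4.3.1), Proposition 3.2 applies and gives $\sum m_i^2\le\sum a_i^2$. Together with (4.3.4), this forces $a_i=m_i$ for all $i$. We are thus in the equality case of Proposition 3.2.

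*Step 4: return to one point.* Restrict to the first factor $\widetilde Y_\Omega$, taking the other coordinates above the base point of $Y$. The pullback of $\mathcal V$ to $\widetilde Y_\Omega$ is then an iterated extension of line bundles numerically equivalent to $m_i\,c_1(\mathcal O(1))$, with the largest $m_i$ as subbundle.

We now use (2.1 $c$). The curve of degree one shows that $m_i\in\mathbb Z$. Numerical and linear equivalence agree on $\widetilde Y_\Omega$, so the line bundles are the $\mathcal O(m_i)$. The vanishing of $H^1$ splits the extensions. Since $Y$ is normal, pushing forward gives the asserted isomorphism on $Y_\Omega$, over the generic point of $X$.

This isomorphism is defined over a $k$-variety dominating $X$. Specializing at its closed points proves the proposition. ∎

**(4.4)** *Proof of Theorem 1.1.* Uniqueness and functoriality were shown in (2.2). Call a point $x$ *good* if $q_x^*\mathcal V|_Y$ is a sum of powers of $\mathcal O(1)$ for every $Y$.

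Suppose $x$ is good. On each $Y$, the summands of degree $\ge m$ span a subbundle that does not depend on the splitting. These subbundles are compatible as $Y$ grows. They define a filtration of $q_x^*\mathcal V$ whose $m$-th quotient is $\mathcal O(m)$ tensored with a trivial bundle.

The bundle $\mathcal O(1)=q_x^*\mathcal L$ is $\Gamma_x$-equivariant. So the translate of this filtration by any element of $\Gamma_x(R)$ has quotients of the same form. Negative powers of $\mathcal O(1)$ have no sections on $\mathcal Q\times\operatorname{Spec}R$, hence the two filtrations coincide. The filtration therefore descends to $\mathcal M$. Its quotients are $\mathcal L^m\otimes\mathcal U_m$, with $q_x^*\mathcal U_m$ trivial.

Assume first that $k$ is uncountable. There are countably many $Y$, so good points exist by Proposition 4.3. The class $\operatorname{ch}_2(\mathcal U_m)$ vanishes on $Y\subset\mathcal Q_x$, whereas $h^2$ does not. By Lemma 4.2, all levels of $\mathcal U_m$ are zero. Proposition 4.3 now shows that $q_y^*\mathcal U_m$ is trivial for all $y$ outside a countable set. By Proposition 2.3, $\mathcal U_m$ is an evaluation bundle.

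If $k$ is countable, apply this result over an uncountable algebraically closed extension $K$. Choose $x\in X(k)$ outside the finite subschemes of $X_K$ that occur. By (2.1 $c$), $x$ is good for $\mathcal V_K$, and by specialization it is good for $\mathcal V$. The construction above thus yields the filtration over $k$, and each $\mathcal U_m$ corresponds to a representation of $\Gamma_x$ defined over $k$. Over $K$ this representation factors through some $G_D$. The smallest such $D$ is invariant under $\operatorname{Aut}(K/k)$, hence defined over $k$. The factorization therefore holds over $k$.

It remains to prove exactness. Let $0\to\mathcal V'\to\mathcal V\to\mathcal V''\to0$ be an exact sequence of vector bundles. By Lemma 4.2, the levels of $\mathcal V$ are those of $\mathcal V'$ together with those of $\mathcal V''$. Restrict the sequence to a line in some $Y\subset\mathcal Q_x$, with $x$ general. By Proposition 4.3, the middle term becomes isomorphic to the direct sum of the outer ones. Comparing the dimensions of the spaces $\operatorname{Hom}(\mathcal V'',-)$ on this line shows that the restricted sequence splits. Hence $0\to W'_m\to W_m\to W''_m\to0$ is exact. ∎

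**(4.5)** *Extensions, and proof of the corollaries.* The reductive quotient of $G_D$ is a product of copies of $G$, indexed by the points of $D$. So the irreducible representations of $G(\mathbb O)$ are the finite tensor products of irreducible representations of $G$ placed at distinct points. By Theorem 1.1, the assignment $\mathcal V\mapsto\sum_m\mathcal L^m[W_m]$ is additive. It is inverse to the natural ring homomorphism from $\mathbb Z[\mathcal L^{\pm1}]\otimes\bigotimes_xR(G)$ to the Grothendieck ring. This proves Corollary 1.2.

Now let $k=\mathbb C$ and $m\ge0$. Let $x_j$ be distinct points and $L(\omega_j)$ the irreducible representations of $G$ with highest weights $\omega_j$. Teleman's Borel–Weil–Bott theorem [T] describes the cohomology of
$$\mathcal L^m\otimes\bigotimes_j\mathcal E_{x_j}(L(\omega_j))$$
in terms of the shifted action of the affine Weyl group at level $m$. The cohomology vanishes unless each $\omega_j$ is carried by some element $w_j$ to a dominant weight of level $\le m$. In that case it is concentrated in degree $\sum\operatorname{length}(w_j)$. There it is isomorphic to the space of sections for the weights $w_j\cdot\omega_j$, which is a space of conformal blocks. This computes the groups $\operatorname{Ext}^1$ that glue the irreducible constituents in Theorem 1.1.

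In particular $H^1(\mathcal M,\mathcal L^m)=0$ for $m\ge0$. So $\mathcal V$ is a sum of powers of $\mathcal L$ whenever all the $W_m$ are trivial representations. Since $G_D$ is perfect, a nontrivial $W_m$ has a nontrivial composition factor, and hence has dimension $\ge n(G)$. If its dimension equals $n(G)$, it is an irreducible representation of $G$ placed at one point. Conversely, such a representation gives an indecomposable bundle by (2.2.1). This proves Corollary 1.3. ∎

Let $\theta$ be the highest root. The same theorem gives
$$H^1\bigl(\mathcal M,\mathcal L\otimes\mathcal E_x(L(2\theta))\bigr)\simeq H^0(\mathcal M,\mathcal L)\neq0 .$$
So there are nonsplit extensions of $\mathcal O$ by $\mathcal L\otimes\mathcal E_x(L(2\theta))$, and for these the filtration of Theorem 1.1 does not split. For $E_8$ the right-hand side has dimension one [So], so each point of $X$ determines one such bundle, of rank $27001$.

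**(4.6)** *Parabolic structures.* Fix distinct points $y_1,\dots,y_l$ and parabolic subgroups $P_j\supset T$. Let $\mathcal M^{par}$ be the stack of $G$-bundles with a reduction to $P_j$ at each $y_j$. Let $\mathcal K\subset G(\mathbb O)$ be the inverse image of $\prod P_j$. Representations of $\mathcal K$ define evaluation bundles on $\mathcal M^{par}$.

**Theorem 4.7.—** *Theorem 1.1 holds for $\mathcal M^{par}$, with $\mathcal K$ in place of $G(\mathbb O)$.*

*Proof:* We use only points $x$ and sets $S$ that avoid the $y_j$, and we give the trivial bundle its standard reductions. By (2.2), $\mathcal Q_S\to\mathcal M^{par}$ is a torsor under the inverse image of $\prod P_j$ in $\Gamma_S$. Then (2.2.1) follows as before.

In Proposition 2.3, add the $y_j$ to $\Sigma$, and let $J\subset A$ be the ideal of functions vanishing at them. The representation $\rho$ is defined on $T(A)$ and on the $u_\beta(J)$. Step 2, applied to $J$ in place of $A$, gives $f\ne0$ with $u_\beta(fJ)\subset\ker\rho$. After multiplying $f$ by a nonzero element of $J$, Step 3 is unchanged.

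By the Leray–Hirsch theorem, $H^*(\mathcal M^{par})$ is generated over $H^*(\mathcal M)$ by the characteristic classes of positive degree of the $P_j$-reductions. Add these classes to the generators of $I$. They vanish on $\mathcal Q_S$, and on $BT$ they give polynomials in $\nu$ alone. In the proof of Lemma 4.2, the only new terms of $\operatorname{ch}_2$ that involve $\lambda$ are products of $(\lambda,\nu)$ with linear forms in $\nu$. These affect neither of the two comparisons made there.

Finally, Proposition 4.3 uses equivariance of $V$ only under $T$, which preserves the standard reductions. So that proposition and (4.4) apply as written. ∎
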